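# A perturbative Casson invariant for all simply connected simple groups and all closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Taubes [T] identified Casson's invariant of an integral homology 3-sphere with a signed count of irreducible perturbed flat $SU(2)$-connections. For larger groups, or for manifolds with homology, irreducible solutions can branch off reducible ones as the perturbation moves, and the count must be corrected. Cappell, Lee and Miller announced a program to do this for all semisimple groups and closed 3-manifolds [CLM1]. In [CLM2, Theorem 3.4] they obtained a $\frac14\mathbb Z$-valued $SU(3)$-invariant $\Lambda_{SU(3)}$ of integral homology spheres. It can be computed with large perturbations, provided the nontrivial solutions have isotropy $\mathbb Z/3$ or $U(1)$.

Here $G$ is any compact, simple, simply connected Lie group, and $X$ is any closed, connected, oriented 3-manifold. We define an invariant $N_G(X)$ and a real valued companion $\lambda_G(X)$ with the following properties.

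1. $N_G(X)$ is an integer. It is one coefficient of an invariant $\mathbf N_G(X)$ in the free abelian group on the conjugacy classes of closed subgroups of $G/Z(G)$.
2. $N_G(X)$ can be computed from every nondegenerate holonomy perturbation, whatever its size and whatever isotropy groups occur.
3. The weights of the reducibles in $\lambda_G$ are given in closed form. For $SU(n)$ they are sums over trees.
4. $\lambda_G(-X)=(-1)^{(1+b_1(X))\operatorname{rank}G}\lambda_G(X)$.
5. For lens spaces of order prime to $n$, $\lambda_{SU(n)}$ is an explicit polynomial in a Dedekind sum.

Walker [Wal] treated $SU(2)$ on rational homology spheres, and Curtis [C] treated $SO(3)$, $U(2)$, $Spin(4)$ and $SO(4)$. For $SU(3)$ on integral homology spheres, Boden and Herald [BH] defined a real valued invariant and Boden, Herald and Kirk [BHK] an integer valued one, both using small perturbations. Lim [L] obtained an integer invariant by adding a count of $U(2)$-monopoles.

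The closest work is that of Bai and Zhang [BZ]. They prove that complex valued $SU(n)$-invariants of integral homology spheres exist for all $n$, using small perturbations. Their weights are defined inductively and written out for $n=4$. They leave open the existence of invariants valued in $\mathbb Z$ or in the free abelian group on conjugacy classes, and they ask about the behaviour as $n\to\infty$. Property 1 settles the first question, and Property 5 gives examples for the second. We rely on their transversality theorem. The use of equivariant spectral flow and the equivariant Euler characteristic in this problem is also theirs.

Our formula has three terms, as does that of [CLM2]:
$$
\begin{aligned}
N_G(X)&=N'(X,h)+N''(X,h)-\operatorname{Wall}(h),\\
N'(X,h)&=(-1)^{\dim G}\sum_{[A]\text{ irreducible}}(-1)^{SF(\theta,A,h)},\\
N''(X,h)&=\sum_{[A]\text{ reducible}}\varepsilon(A,h)\,n(\Gamma_A,I(A,h)).
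\end{aligned}\tag{1.1}
$$
The index $I(A,h)$ is a real linear combination of representations of the isotropy group $\Gamma_A$. It is built from rho invariants, so it makes sense even when $A$ cannot be joined to the trivial connection through reducibles of the same type. The integer weight $n$ is obtained by rounding $I$ on all subgroups of $\Gamma_A$ at once.

The sum $N'+N''$ is unaffected by bifurcations and by births and deaths. It jumps only when a reducible solution crosses one of certain level sets of Chern–Simons functions. The term $\operatorname{Wall}(h)$ is a finite weighted count of these crossings, and it vanishes for small $h$.

This term takes the place of the Floer correction of [CLM2], with one difference. The Floer correction is read from the chain complex of $h$, whereas $\operatorname{Wall}(h)$ is computed along a path from $0$ to $h$, although its value is independent of the path. We do not give a Floer-theoretic expression for it, and we do not assert that $N_{SU(3)}=\Lambda_{SU(3)}$.

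The index is constructed in §2, and the main result, Theorem 3.8, is proved in §3. Properties 3 and 4 and a comparison with earlier invariants are in §4. Lens spaces are treated in §5.

## 2. Review of the work of Bai and Zhang, and a real valued index

Fix a metric on $X$. Let $\mathcal B$ be the space of gauge equivalence classes of connections on $X\times G$, with the usual Sobolev completions, and let $\theta$ be the product connection. Put $\bar G=G/Z(G)$ and $\Gamma_A=\operatorname{Stab}(A)/Z(G)$. Evaluation at a base point embeds $\Gamma_A$ in $\bar G$. Its Lie algebra is $\gamma_A=\ker d_A\subset\Omega^0(X;\mathfrak g)$. We call $A$ *irreducible* if $\Gamma_A=1$.

Let $\mathcal F$ be a Banach space of holonomy perturbations as in [KM, §3]. For $h\in\mathcal F$, let $\mathcal M_h\subset\mathcal B$ be the set of *$h$-flat* connections, the solutions of $*F_A+\nabla h(A)=0$. Put
$$
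\mathcal H=*d_A+\operatorname{Hess}h(A),\qquad K(A,h)(\xi,b)=(d_A^*b,\ d_A\xi+\mathcal Hb)
$$
on $(\Omega^0\oplus\Omega^1)(X;\mathfrak g)$. If $A$ is $h$-flat, then $\mathcal Hd_A=0$ and $\ker K(A,h)=\gamma_A\oplus H^1_{A,h}$, where $H^1_{A,h}\cong\ker\mathcal H/\operatorname{im}d_A$. We call $A$ *nondegenerate* if $H^1_{A,h}=0$, and $h$ nondegenerate if all of $\mathcal M_h$ is.

We use the following known facts.

**(2.1)**

(a) The gradient $\nabla h(A)$ is smooth in $(A,h)$, and $\operatorname{Hess}h(A)$ is a continuous family of bounded operators on $L^2$. Solutions are smooth in a suitable gauge. The projection $\{([A],h):[A]\in\mathcal M_h\}\to\mathcal F$ is proper [KM, §3].

(b) Nondegenerate perturbations are dense in $\mathcal F$.

(c) Along a generic smooth path joining two nondegenerate perturbations, only countably many times are degenerate, and at each of them exactly one point of the moduli space is degenerate. Being generic, such a path can be taken arbitrarily close to the straight segment.

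Parts (b) and (c) are [BZ, Corollaries 4.20 and 4.21], restated in [Ba, §2]. They hold for all our $X$ and $G$. As Bai and Zhang point out, it is their construction of an equivariant index that requires $SU(n)$ and a homology sphere. We now replace that construction.

For a compact group $\Gamma$, let $RO(\Gamma)_{\mathbb R}$ be the real vector space with basis the irreducible real representations. *Coefficients* refer to this basis. For a path of $\Gamma$-equivariant self-adjoint operators from $K_0$ to $K_1$, let $SF\in RO(\Gamma)$ be the spectral flow in the $(-\epsilon,-\epsilon)$ convention. Put
$$\Delta(K_0,K_1)=2SF-\ker K_1+\ker K_0 .$$
This is the net change of the positive part minus the negative part.

Let $A$ be smooth and let $\Gamma\subset\Gamma_A$ be closed. The adjoint bundle splits into parallel $\Gamma$-isotypic subbundles $\mathfrak g_W$. With $\eta_0$ the eta invariant of the untwisted operator, define
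$$
\rho(A,h)=\sum_W\frac{\eta\big(K(A,0)|\mathfrak g_W\big)-\eta_0\operatorname{rank}\mathfrak g_W}{\dim W}\,W+\Delta\big(K(A,0),K(A,h)\big).
$$
Every eigenspace in $\mathfrak g_W$ is a multiple of $W$, so this definition commutes with restriction to subgroups. It is also gauge invariant.

The variation formula for eta invariants [APS] has three consequences.

**(2.2)**

(a) If $\Gamma$ fixes $A$ and $B$, then
$$\rho(B,h')-\rho(A,h)=\Delta\big(K(A,h),K(B,h')\big)-2c(A,B).$$
The coefficient of $W$ in $c(A,B)$ is a universal constant times the relative Chern–Simons integral of $A$ and $B$ on $\mathfrak g_W$, divided by $\dim W$. It is smooth in $B$, and it tends to $0$ as $B\to A$, uniformly in $\Gamma$ and $W$.

(b) If the metric varies and $\ker K(A,h)$ has constant dimension, then $\rho(A,h)$ is constant.

(c) The rho invariants of flat $O(m)$-bundles take finitely many values modulo $\mathbb Z$. Indeed, they are locally constant modulo $\mathbb Z$ on the compact real algebraic set $\operatorname{Hom}(\pi_1X,O(m))$.

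For an $h$-flat connection $A$, define
$$
I(A,h)=\tfrac12\big(\gamma_A-H^1_{A,h}-\rho(A,h)\big)\in RO(\Gamma_A)_{\mathbb R},\qquad
\varepsilon(A,h)=(-1)^{SF(\theta,A,h)+\dim G-\dim\Gamma_A}.
\tag{2.3}
$$
Here $SF(\theta,A,h)$ is the ordinary spectral flow from $K(\theta,0)$ to $K(A,h)$. A gauge transformation changes it by a multiple of four times the dual Coxeter number, so $\varepsilon$ is well defined. The set $\mathcal M_h$ and the dimensions of the kernels do not depend on the metric. Hence neither do $\varepsilon$ and, by (2.2b), $I$.

Let $A_*$ be $h_*$-flat, with isotropy $\Gamma_*$ and Lie algebra $\gamma_*$, and put $E=H^1_{A_*,h_*}$. In the Coulomb slice at $A_*$, the implicit function theorem solves the component of the equation orthogonal to $E$. This gives an equivariant map $x\mapsto A_*+x+\psi_h(x)$ on a ball in $E$.

The perturbed Chern–Simons functional pulls back to a $\Gamma_*$-invariant function $f_h$ on this ball, smooth in $(x,h)$. For $h$ near $h_*$, the critical orbits $\Gamma_*x$ of $f_h$ correspond bijectively to the points $[A]\in\mathcal M_h$ near $[A_*]$, and $\Gamma_A=\Gamma_x$. We call this Kuranishi model a *chart*. Write $V_x$ for the negative space of $\operatorname{Hess}_xf_h$.

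**Lemma 2.4.** *In a sufficiently small chart, $A$ is nondegenerate if and only if the critical orbit of $x$ is. For every solution in the chart,*
$$
I(A,h)=I(A_*,h_*)|_{\Gamma_x}+V_x+c(A_*,A),\qquad \varepsilon(A,h)=(-1)^{\dim V_x}\varepsilon(A_*,h_*).
$$

*Proof.* We work $\Gamma_x$-equivariantly. Let $K_*=K(A_*,h_*)$. For an operator $K'$ close to $K_*$, the element $\Delta(K_*,K')$ is the positive part minus the negative part of the small eigenspaces of $K'$. By Sylvester's law it can also be computed from the Schur complement of $K'$ on $\ker K_*=\gamma_*\oplus E$. This Schur complement has kernel isomorphic to $\ker K'$.

Let $\mathcal H$ be the Hessian at $(A,h)$, and let $\pi$ be the orthogonal projection of $\Omega^0$ onto $\gamma_*^\perp$. We deform $K(A,h)$ through operators
$$K_D(\xi,b)=(D^*b,\ D\xi+\mathcal Hb),$$
all close to $K_*$.

First take $D=d_A(\pi+s(1-\pi))$, with $s$ going from $1$ to $0$. Then $K_D$ is the direct sum of $\mathcal H$ on $\ker d_A^*$ and an operator on $\Omega^0\oplus\operatorname{im}d_A$. The first summand is independent of $s$. The second anticommutes with the grading, so its spectrum is symmetric. Thus $\Delta(K_*,K_D)$ does not change.

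Next take $D=d_B\pi$, with $B$ moving linearly from $A$ to $A_*$. The operator $\pi d_A^*d_B\pi$ is invertible on $\gamma_*^\perp$, being close to the Laplacian of $A_*$. Applying $\pi d_A^*$ to $D\xi+\mathcal Hb=0$ therefore gives $\pi\xi=0$. Hence
$$\ker K_D=\gamma_*\oplus(\ker\mathcal H\cap\ker D^*).$$
By the same invertibility, the second summand is isomorphic to
$$\ker\mathcal H/d_A\gamma_*^\perp\cong H^1_{A,h}\oplus\gamma_*/\gamma_A.$$
The kernel has constant dimension, so again $\Delta(K_*,K_D)$ does not change.

At the end $D=d_{A_*}$. The equations defining the Schur complement at $y\in E$ now say that $b$ lies in the Coulomb slice, has $E$-component $y$, and solves the linearized equation orthogonally to $E$. Thus $b=y+d_x\psi_h(y)$, and the Schur complement is $0\oplus\operatorname{Hess}_xf_h$.

Write $E=V^+\oplus V^0\oplus V_x$ according to the sign of this Hessian. We have shown that
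$$
\Delta(K_*,K(A,h))=V^+-V_x,\qquad V^0=H^1_{A,h}+\gamma_*-\gamma_A .
$$
The second identity gives the assertion about nondegeneracy. Substituting both in (2.2a) and (2.3) gives the formula for $I$. They also show that the spectral flow from $K_*$ to $K(A,h)$ is $\gamma_A-\gamma_*-V_x$, which gives the formula for $\varepsilon$. ∎

For small perturbations the term $c$ can be removed, following the idea of [BH]. Let $\Sigma\subset\mathbb R$ consist of the integer translates of $0$ and of all coefficients of $I(\hat A,0)|_L$, where $\hat A$ is flat and $L\subset\Gamma_{\hat A}$ is closed. The ranks of the bundles $\mathfrak g_W$ and the dimensions of the $W$ are at most $\dim G$. So $\Sigma/\mathbb Z$ is finite by (2.2c). Let $u_0>0$ be the least distance between distinct points of $\Sigma$.

Fix $0<\delta\le u_0/4$. By (2.1a) there is a ball $O_\delta\subset\mathcal F$ about $0$ with the following property. For $h\in O_\delta$, every $h$-flat $A$ lies in a chart centred at a flat $\hat A$, and all coefficients of all restrictions of $c(\hat A,A)$ are less than $\delta$ in absolute value. Put
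$$
\hat I(A,h)=I(A,h)-c(\hat A,A).
$$
By Lemma 2.4, every restriction of $\hat I$ has coefficients in $\Sigma$. It is therefore obtained from the same restriction of $I$ by moving each coefficient to the nearest point of $\Sigma$. In particular, $\hat I$ does not depend on $\hat A$.

In a small chart at any $(A_*,h_*)$ with $h_*\in O_\delta$, we have
$$
\hat I(A,h)=\hat I(A_*,h_*)|_{\Gamma_x}+V_x. \tag{2.5}
$$
Indeed, both sides have coefficients in $\Sigma$, and these differ by less than $u_0$.

## 3. Correction terms via the Euler ring

The Euler ring $U(H)$ of a compact Lie group $H$ is the free abelian group on the orbit types $[H/L]$ [tD, IV.1]. A finite $H$-CW complex has a class in $U(H)$, the alternating sum of its cells, and multiplication is Cartesian product. Restriction and induction satisfy the projection formula
$$\operatorname{Ind}_L^H(Y\cdot Y'|_L)=\operatorname{Ind}_L^H(Y)\cdot Y'.$$

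For a representation $V$ with unit disc $D(V)$ and unit sphere $S(V)$, put
$$\chi(V)=[D(V)]-[S(V)],\qquad\langle V\rangle=(-1)^{\dim V}\chi(V).$$
Then $\langle V\oplus V'\rangle=\langle V\rangle\langle V'\rangle$ and $\langle\mathbb R\rangle=1$.

Multiplication by $\langle V\rangle$ sends $[H/L]$ to $\pm[H/L]$ plus orbits with smaller isotropy. Descending chains of closed subgroups terminate, so this map is bijective. Thus $\langle V\rangle$ is a unit (compare [GR]). It is therefore defined for all $V\in RO(H)$, and its coefficient at $[H/H]$ is $\pm1$.

The next lemma is a form of Gęba's equivariant gradient degree [Ge].

**Lemma 3.1.** *Let $\Omega$ be a closed ball about $0$ in a representation $E$ of $H$. Let $f_*$ be a smooth invariant function with no critical point on $\partial\Omega$. Then the sum*
$$\sum_{\text{critical orbits }Hx\subset\Omega}\operatorname{Ind}_{H_x}^H\chi(V_x)$$
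*is the same for all invariant $f$ that are sufficiently $C^1$-close to $f_*$ and have nondegenerate critical orbits.*

*Proof.* On a closed $H$-manifold, invariant functions with nondegenerate critical orbits are dense, and each gives an equivariant handle decomposition [Was]. For any such function, the displayed sum taken over the whole manifold is the class of the manifold.

Choose such a function $F$ on the sphere $E\cup\infty$, close to $f_*$ on $\Omega$. Let $\beta$ be an invariant cutoff supported in the interior of $\Omega$, equal to $1$ on $\Omega$ outside a collar on which $df_*\ne0$. The critical orbits of $F+\beta(f-F)$ are those of $f$ in $\Omega$ and those of $F$ outside $\Omega$. The latter do not depend on $f$. ∎

A *weighting* is a family of additive maps $\Psi_{H,I}$ from $U(H)$ to a fixed abelian group. It is indexed by closed $H\subset\bar G$ and $I\in RO(H)_{\mathbb R}$, is invariant under conjugation, and satisfies
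$$
\Psi_{H,I+V}(Y)=\Psi_{H,I}(\langle V\rangle Y)\quad(V\in RO(H)),\qquad
\Psi_{H,I}\circ\operatorname{Ind}_L^H=\Psi_{L,I|_L}. \tag{3.2}
$$
Its *weights* are $w(H,I)=\Psi_{H,I}(1)$. For a representation $V$ of $L\subset H$, the two rules give
$$
(-1)^{\dim V}w(L,I|_L+V)=\Psi_{H,I}\big(\operatorname{Ind}_L^H\chi(V)\big). \tag{3.3}
$$

We construct two kinds of weighting. For $0\le u<1$, let $\lfloor I\rfloor_u\in RO(H)$ be obtained by replacing each coefficient $a$ of $I$ by $\lfloor a+u\rfloor$. Rounding does not commute with restriction, so we round separately on each subgroup.

**Lemma 3.4.** *The elements*
$$b_L(I)=\operatorname{Ind}_L^H\big\langle-\lfloor I|_L\rfloor_u\big\rangle,$$
*one for each conjugacy class of closed $L\subset H$, form a basis of $U(H)$. The rule $\Psi^u_{H,I}(b_L(I))=[\bar G/L]$ defines a weighting with values in $U(\bar G)$.*

*Its weight $w^u(H,I)$ depends on $I$ only through the rounded coefficients of the nontrivial representations in the restrictions $I|_L$. Moreover $w^u(1,I)=[\bar G/1]$.*

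*Proof.* The element $b_L(I)$ is $\pm[H/L]$ plus orbits with smaller isotropy, so these elements form a basis. For $V\in RO(H)$ we have
$$\lfloor(I+V)|_L\rfloor_u=\lfloor I|_L\rfloor_u+V|_L.$$
The projection formula then gives $\langle V\rangle b_L(I+V)=b_L(I)$, which is the first rule of (3.2). Induction from a subgroup $H'$ carries $b_L(I|_{H'})$ to $b_L(I)$, which is the second. The last two assertions follow from $\langle\mathbb R\rangle=1$. ∎

The second weighting is real valued. It is modelled on the abelianization of stabilizers in Donaldson–Thomas theory [JS].

Define $\sigma_H:U(H)\to\mathbb Q$ by $\sigma_H[H/L]=1/|L|$ for finite $L$, and $\sigma_H[H/L]=0$ otherwise. Then $\sigma_H\operatorname{Ind}_L^H=\sigma_L$, and so
$$\sigma_H([H/L]\,Y)=\sigma_L(Y|_L).$$

Let $T$ be a maximal torus of $H$. The product $[T/L][T/L']$ equals $[T/L\cap L']$ if $LL'=T$. Otherwise it is $0$, because the orbit space is a torus of positive dimension. Hence $U(T)$ is graded by the dimension of orbits.

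For a nontrivial character $\alpha$, put $e_\alpha=[T/\ker\alpha]$. Then $e_\alpha^2=0$ and $\langle\mathbb C_\alpha\rangle=1-e_\alpha$. If $I|_T$ has coefficient $I_\alpha$ at $\mathbb C_\alpha$, define
$$
\langle I\rangle_T=\prod_{\pm\alpha}(1-I_\alpha e_\alpha)\in U(T)\otimes\mathbb R.
$$
This agrees with $\langle I\rangle|_T$ when $I\in RO(H)$.

Let $F_H\in U(T)$ be the class of $H/T$. Each component of $H/T$ is $T$-diffeomorphic to $H^0/T$. A height function on this adjoint orbit gives
$$
F_H=|\pi_0H|\sum_{v\in\mathcal W(H^0)}\ \prod_{\alpha>0,\ v^{-1}\alpha<0}(1-e_\alpha),
$$
where $\mathcal W$ is the Weyl group and $\alpha$ runs over roots. Thus $F_H$ is a positive integer plus a nilpotent element, and $F_H^{-1}$ is a rational polynomial in $F_H$.

**Lemma 3.5.** *The rule $\Psi_{H,I}(Y)=\sigma_T\big(Y|_T\,\langle I\rangle_T\,F_H^{-1}\big)$ defines a real valued weighting.*

*Proof.* The first rule of (3.2) is clear. Both sides of the second are polynomial in $I$, so it suffices to treat $I\in RO(H)$. By the projection formula we may then take $I=0$.

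Write $\phi_H=\Psi_{H,0}$. Choose a rational polynomial $p$ with $p(F_H)=F_H^{-1}$, and put $P_H=[H/T]\,p([H/T])$. Then $\phi_H(Y)=\sigma_H(YP_H)$. We must therefore prove, for $Y\in U(L)$, that
$$\sigma_L(Y\,P_H|_L)=\sigma_L(Y\,P_L).$$

Both $P_H|_L$ and $P_L$ are combinations of orbits with abelian isotropy, and both restrict to $1$ on every torus in $L$. For abelian $B\subset L$, a check on orbits gives
$$\sigma_L([L/B]\,Y')=\sigma_B(Y'|_B)=\sigma_{B^0}(Y'|_{B^0})/[B:B^0].$$
This depends only on the restriction of $Y'$ to the torus $B^0$. Hence both sides of the required identity equal $\sigma_L(Y\,P_H|_L\,P_L)$. ∎

From now on $w$, without superscript, denotes the weights of Lemma 3.5. Note that $w(1,I)=1$.

Call a function $\omega([A],h)$ of solutions *conserved at* $(A_*,h_*)$ if there is an additive map $\Psi$ on $U(\Gamma_*)$ such that
$$\omega([A],h)=\Psi\big(\operatorname{Ind}_{\Gamma_x}^{\Gamma_*}\chi(V_x)\big)$$
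throughout some chart at $(A_*,h_*)$.

**Proposition 3.6.** *Let $O\subset\mathcal F$ be an open ball. Let $\mathcal U\subset\mathcal B$ be an open set whose boundary misses $\mathcal M_h$ for every $h\in O$. Suppose $\omega$ is conserved at every $(A,h)$ with $h\in O$ and $[A]\in\mathcal M_h\cap\mathcal U$. Then $\sum_{\mathcal M_h\cap\mathcal U}\omega$ is the same for all nondegenerate $h\in O$.*

*Proof.* Join two such perturbations by a path $h_t$ in $O$ as in (2.1c), and fix a time $t_*$. Nondegenerate solutions are isolated, so the compact set $\mathcal M_{h_{t_*}}\cap\mathcal U$ is countable.

If it has a degenerate point, take a chart there inside $\mathcal U$. By countability, we can choose a ball $\Omega$ in the chart whose boundary contains no critical point of $f_{h_{t_*}}$. The solutions not coming from $\Omega$ form a compact set of nondegenerate points, so there are finitely many. Give each of them a chart, with $E=0$.

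By properness, for $t$ near $t_*$ each point of $\mathcal M_{h_t}\cap\mathcal U$ comes from exactly one of these charts, the first being cut down to $\Omega$. By Lemmas 2.4 and 3.1, each chart contributes the same amount at all nondegenerate times near $t_*$. The nondegenerate times are dense, so the sum takes one value along the whole path. ∎

We now define the wall term. Fix $0<u<u_0$. A solution $(A,h)$ is *on the wall* if, for some closed $L\subset\Gamma_A$, the coefficient in $I(A,h)|_L$ of some nontrivial irreducible representation lies in $\mathbb Z-u$. Irreducible connections are never on the wall.

The index $I(A,h)$ involves only representations occurring in $\mathfrak g$. So the coefficients in question are the values on $I(A,h)$ of finitely many linear forms, with integer entries between $0$ and $\dim G$. Put
$$\omega^u([A],h)=\varepsilon(A,h)\,w^u(\Gamma_A,I(A,h)).$$

Suppose $(A_*,h_*)$ is off the wall. In a small chart, the term $c$ of Lemma 2.4 then alters none of the roundings on which $w^u$ depends. Lemma 3.4 and (3.3) give:

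**(3.7)** *The wall is closed, and $\omega^u$ is conserved at every solution off the wall.*

Let $h_t$, $0\le t\le1$, be a piecewise smooth path from $0$ to a nondegenerate $h$. We call it *$u$-regular* if the following hold at each wall point $(A,h_t)$:

- $0<t<1$, and the path is smooth near $t$;
- $A$ is nondegenerate, so it lies on a smooth arc $A_s$ of $h_s$-flat connections;
- each coefficient that puts $(A,h_t)$ on the wall has nonzero derivative along this arc.

The wall points are then isolated, and so finite in number by compactness. Define
$$
\mathbf{Wall}(h)=\sum_{\text{wall points}}\ \Big(\lim_{s\downarrow t}\omega^u([A_s],h_s)-\lim_{s\uparrow t}\omega^u([A_s],h_s)\Big)\in U(\bar G).
$$
The segment $th$ may be used whenever it is $u$-regular.

**Theorem 3.8.** *Let $G$ be compact, simple and simply connected, and let $X$ be a closed, connected, oriented 3-manifold.*

*(a) For nondegenerate $h\in O_\delta$, the sums*
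$$
\mathbf N_G(X)=\sum_{[A]\in\mathcal M_h}\varepsilon(A,h)\,w^0(\Gamma_A,\hat I(A,h))\in U(\bar G),
$$
$$
\lambda_G(X)=\sum_{[A]\in\mathcal M_h}\varepsilon(A,h)\,w(\Gamma_A,\hat I(A,h))\in\mathbb R
$$
*depend only on $G$ and the oriented diffeomorphism type of $X$.*

*(b) Let $h\in\mathcal F$ be any nondegenerate perturbation. There exist $u\in(0,u_0)$ and a $u$-regular path from $0$ to $h$. For every such $u$ and every such path,*
$$
\mathbf N_G(X)=\sum_{[A]\in\mathcal M_h}\varepsilon(A,h)\,w^u(\Gamma_A,I(A,h))-\mathbf{Wall}(h).
$$

We define the integer $N_G(X)$ to be the coefficient of the free orbit $[\bar G/1]$ in $\mathbf N_G(X)$. Taking this coefficient in (b) gives (1.1).

*Proof.* (a) By (2.5), (3.3) and the sign formula of Lemma 2.4, both summands are conserved at every solution over $O_\delta$. Proposition 3.6, with $\mathcal U=\mathcal B$, shows that the sums are independent of $h$.

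We saw that $\mathcal M_h$, $\varepsilon$ and $I$ are independent of the metric. Hence so are $\Sigma$ and $\hat I$. The space $\mathcal F$ is built from a countable family of cylinder functions, and any two choices are contained in a third, built from the union of the families. So the choice of $\mathcal F$ is also immaterial. An orientation preserving diffeomorphism carries one set of choices to another, which proves (a).

(b) Suppose first that $\delta<\min(u,u_0-u)$. If $a\in\Sigma$ and $|e|<\delta$, then $a+e+u$ lies in $(a,a+u_0)$, an interval containing no integer. So there are no wall points over $O_\delta$, and there
$$
w^u(\Gamma_A,I(A,h))=w^0(\Gamma_A,\hat I(A,h)). \tag{3.9}
$$

To find a regular path, take $\delta=u_0/4$. Go linearly from $0$ to a nondegenerate point of $O_\delta$, and continue to $h$ along a path as in (2.1c). We choose $u$ in $(u_0/3,2u_0/3)$, so that the first part has no wall points.

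Along the second part there are only countably many degenerate solutions, and finitely many solutions at the ends. The nondegenerate solutions are covered by countably many arcs. On each arc the relevant coefficients are finitely many smooth functions of $t$, by Lemma 2.4 and (2.2a). By Sard's theorem, the path is $u$-regular for almost every $u$ in the interval.

Now take any $u\in(0,u_0)$ and any $u$-regular path. Suppose $h_t$ has no wall points. By (3.7) and properness, neither does any perturbation in some ball about $h_t$. By Proposition 3.6, $\sum\omega^u$ takes a single value $\Phi(t)$ on the nondegenerate perturbations in this ball. The function $\Phi$ is locally constant on the set of such $t$. By (3.9) we have $\Phi(0)=\mathbf N_G(X)$, and $\Phi(1)$ is the sum in (b).

Let $t$ be one of the finitely many remaining times. Its wall points are nondegenerate. So they have disjoint closed neighbourhoods in $\mathcal B$, each containing exactly one solution, in its interior, for every perturbation near $h_t$. Let $\mathcal U$ be the complement of these neighbourhoods.

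By Proposition 3.6, $\mathcal U$ contributes equally to $\Phi$ on the two sides of $t$. For $s\ne t$ near $t$, each removed neighbourhood contributes $\omega^u([A_s],h_s)$, because $A_s$ is nondegenerate and off the wall. So the jump of $\Phi$ at $t$ is the sum of the corresponding terms of $\mathbf{Wall}(h)$. Adding the jumps proves (b). ∎

## 4. Properties of $N_G(X)$ and $\lambda_G(X)$

We first evaluate the real weights for $SU(n)$. Write $A=\bigoplus_{i=1}^rA_i^{\oplus m_i}$, with the $A_i$ distinct irreducible unitary connections. Then $\Gamma_A=\big(\prod U(m_i)\big)/U(1)$.

The nontrivial irreducible representations of $\Gamma_A$ in $\mathfrak{su}(n)$ are $\operatorname{Hom}(\mathbb C^{m_i},\mathbb C^{m_j})$ for $i<j$, and $\mathfrak{su}(m_i)$ for $m_i>1$. Let $I_{ij}=I_{ji}$ and $I_{ii}$ be their coefficients in $I$.

**Theorem 4.1.** *For $G=SU(n)$,*
$$
w(\Gamma_A,I)=\sum_{k\ge1}\frac1{k!}\sum_{(i_a,l_a)}\ \prod_{a=1}^k\frac1{l_a^2}\ \sum_{\mathcal T}\ \prod_{\{a,b\}\in\mathcal T}\big(-l_al_b\,I_{i_ai_b}\big).
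$$
*The second sum runs over sequences $(i_1,l_1),\dots,(i_k,l_k)$ with $l_a\ge1$ and $\sum_{a:\,i_a=i}l_a=m_i$ for every $i$. The third runs over the trees $\mathcal T$ with vertex set $\{1,\dots,k\}$, and the product is over their edges.*

The factors $1/l^2$ and the sums over trees have counterparts in the theory of quiver moduli [MPS], [MR].

*Proof.* Let $H=\Gamma_A$, with diagonal torus $T$, and colour its $\sum m_i$ coordinates by $i$. For a partition $\pi$ of the coordinates into monochromatic blocks of sizes $l_1,\dots,l_k$, let $S_\pi\subset T$ be the subtorus of elements constant on blocks. Put $e_\pi=[T/S_\pi]$.

Regard roots as edges joining coordinates. A product of classes $e_\alpha$ is zero if the edges contain a cycle. Otherwise it is $e_\pi$, where $\pi$ is the partition into components. So $F_H^{-1}$ is a combination of the $e_\pi$. Let $f_l$ be the coefficient of the one-block partition when $H=PU(l)$.

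Taking $S_\pi$-fixed points is a ring endomorphism of $U(T)$ that preserves the coefficient of $e_\pi$. The fixed set in $H/T$ consists of
$$\nu=\prod m_i!\Big/\prod l_a!$$
copies of the product of the flag manifolds of the blocks. So the coefficient of $e_\pi$ in $F_H^{-1}$ is $\nu^{-1}\prod f_{l_a}$.

Each sequence $(i_a,l_a)$ comes from $\nu$ ordered partitions, all conjugate under the Weyl group, and each partition has $k!$ orderings. Writing $S$ for the corresponding subtorus, we obtain
$$
\Psi_{H,I}(Y)=\sum_k\frac1{k!}\sum_{(i_a,l_a)}\prod_af_{l_a}\cdot\sigma_S\big(Y|_S\langle I\rangle_S\big). \tag{4.2}
$$
On $S=U(1)^k/U(1)$, the root joining $a$ and $b$ has coefficient $l_al_bI_{i_ai_b}$ in $I$. Hence $\sigma_S\langle I\rangle_S$ is the stated sum over trees.

It remains to find $f_l$. Take $H=PU(m)$ with $m\ge2$, $I=0$, and $Y=[\mathbb{CP}^{m-1}]=[H/L]$. By (3.2), $\Psi_{H,0}(Y)=\Psi_{L,0}(1)$. This vanishes, because $L$ has two colours, so every term of (4.2) for $L$ has $\dim S>0$.

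The points of $\mathbb{CP}^{m-1}$ with finite $S$-isotropy are those with a nonzero component in each block, and $S$ acts freely on them. Their quotient is the product of an open $(k-1)$-simplex with $\prod\mathbb{CP}^{l_a-1}$. Thus $\sigma_S(Y)=(-1)^{k-1}\prod l_a$.

Put $g(x)=\sum lf_lx^l$. Then (4.2) says that the coefficient of $x^m$ in $1-e^{-g}$ vanishes for $m\ge2$. Since $f_1=1$, we get $g=-\log(1-x)$, and so $f_l=1/l^2$. ∎

Now let $X$ be an integral homology sphere and let $h$ be small. The trivial connection has $\varepsilon=1$ and $\hat I=\frac12\mathfrak g$, so it contributes $0$ to $N_G$. In particular, $N_G(X)\neq0$ implies that $\pi_1X$ has a nontrivial representation in $G$. By Theorem 4.1, the trivial connection contributes $\frac14-\frac14=0$ to $\lambda_{SU(2)}$ and $\frac19-\frac14+\frac18=-\frac1{72}$ to $\lambda_{SU(3)}$.

**Corollary 4.3.** *On integral homology spheres, $N_{SU(2)}=\lambda_{SU(2)}$ is Casson's invariant in the normalization of [CLM2, (1.1)]. For $SU(3)$, put*
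$$r(A)=\tfrac12\big(SF_{\mathfrak h^\perp}(\theta,A)-4cs(\hat A)+2\big)$$
*in the notation of [BH, Theorem 1]. With the second sums taken over the solutions with $\Gamma_A=U(1)$,*
$$
\lambda_{SU(3)}=\sum_{\rm irr}(-1)^{SF}-\sum_{\rm red}(-1)^{SF}r(A)-\tfrac1{72},\qquad
N_{SU(3)}=\sum_{\rm irr}(-1)^{SF}-\sum_{\rm red}(-1)^{SF}\lceil r(A)\rceil .
$$
*Thus $\lambda_{SU(3)}+\frac1{72}$ is the Boden–Herald invariant.*

*Proof.* For $SU(2)$, every nontrivial solution is irreducible and has $\varepsilon=-(-1)^{SF}$.

For $SU(3)$, a nontrivial reducible has $\Gamma_A=U(1)$ and $\varepsilon=-(-1)^{SF}$. On the normal bundle $\mathfrak h^\perp$, of real rank $4$, the ordinary $\Delta$ from $\theta$ to $A$ is $2SF_{\mathfrak h^\perp}+4$. By (2.2a), the coefficient $\hat I_{12}$ is $-\frac12(SF_{\mathfrak h^\perp}+2)$ plus a multiple of $cs(\hat A)$. Gauge invariance fixes the multiple, so $\hat I_{12}=-r(A)$.

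Finally, $w=-\hat I_{12}$, and Lemma 3.4 gives $w^0=[\bar G/U(1)]-\lfloor\hat I_{12}\rfloor[\bar G/1]$. ∎

**Proposition 4.4.** *For all $G$ and $X$,* $\ \lambda_G(-X)=(-1)^{(1+b_1(X))\operatorname{rank}G}\lambda_G(X)$.

*Proof.* Use the perturbation $-h$ on $-X$. The solutions are unchanged, and $K(A,h)$ is replaced by a conjugate of its negative. Thus $\rho$, $c$ and $\Delta$ change sign. If $\hat I=\frac12\gamma_A+J$ on $X$, then $\hat I=\frac12\gamma_A-J$ on $-X$.

The two spectral flows from $\theta$ add up to $\dim\Gamma_A-(1+b_1)\dim G$. So $\varepsilon$ is multiplied by $-1$ to this power.

Let $T$ be a maximal torus of $\Gamma_A$, and let $\iota$ be the ring involution of $U(T)\otimes\mathbb R$ equal to $(-1)^d$ in degree $d$. Then
$$\sigma_T\iota=(-1)^{\dim T}\sigma_T,\qquad \iota\langle I\rangle_T=\langle-I\rangle_T.$$
Multiplication by the longest Weyl element replaces each inversion set by its complement, so $\iota F_{\Gamma_A}=\langle-\gamma_A\rangle_TF_{\Gamma_A}$. Hence
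$$w(\Gamma_A,\tfrac12\gamma_A-J)=(-1)^{\dim T}w(\Gamma_A,\tfrac12\gamma_A+J).$$
The dimension and rank of a compact group have the same parity, and the result follows. ∎

## 5. Calculation of the $SU(n)$-invariant for lens spaces

For a character $\zeta$ of $\pi_1L(p,q)=\mathbb Z/p$, let $\rho(\zeta)$ be the rho invariant of the associated flat complex line bundle. Put $R=\frac12\sum_\zeta\rho(\zeta)$.

Summing the formula of [APS, II, Proposition 2.12] over $\zeta$ gives
$$R=\pm\tfrac12\sum_{j=1}^{p-1}\cot\frac{\pi j}p\cot\frac{\pi qj}p=\pm2p\,s(q,p).$$
Here $s(q,p)$ is the Dedekind sum, and the two signs correspond to the two orientations.

**Theorem 5.1.** *If $n\geq2$ is prime to $p$, then*
$$
\lambda_{SU(n)}(L(p,q))=\frac1{n^2}\binom{nR+\frac n2-1}{n-1}=\frac1{n\cdot n!}\prod_{j=1}^{n-1}\Big(nR+j-\frac n2\Big).
$$

*Proof.* The fundamental group is finite, so $h=0$ is nondegenerate and $\hat I=I$. Every flat connection $A$ is a sum of characters, so it reduces to the maximal torus $T$ of $SU(n)$.

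We first show that $\varepsilon(A,0)=1$ (compare the proof of [DIS, Theorem 8.4]). Since $\Omega_3^{SO}(BT)=0$, the connection $A$ extends to a $T$-connection on a compact, connected, oriented 4-manifold bounded by the lens space. The associated $SU(n)$-bundle is trivial.

Consider $d^*\oplus d^+$ with Atiyah–Patodi–Singer boundary conditions, coupled to the adjoint bundle of this connection and of the product connection. The two indices differ by $\pm SF(\theta,A,0)$, up to the difference in dimension of the boundary kernels. Each operator is the sum of the same $\mathfrak t$-valued part and a complex linear part. So the difference of the indices and the difference of the kernel dimensions are both even. Hence $SF(\theta,A,0)$ is even. So is $\dim G-\dim\Gamma_A$, because $\Gamma_A$ has maximal rank.

By (2.3), the coefficients in Theorem 4.1 are
$$I_{\zeta\zeta'}=\tfrac12\delta_{\zeta\zeta'}-\tfrac12\rho(\zeta\bar\zeta').$$
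Summing that theorem over all flat connections gives a sum over all sequences $(\zeta_a,l_a)$ with $\sum l_a=n$ and $\prod\zeta_a^{l_a}=1$.

Fix the $l_a$ and a tree. Multiplying every $\zeta_a$ by one character $\zeta$ preserves the summand and multiplies $\prod\zeta_a^{l_a}$ by $\zeta^n$. As $n$ is prime to $p$, the constraint selects exactly one sequence from each orbit of this action. So we may sum freely over the ratios $\zeta_a\bar\zeta_b$ along the edges. Each edge then contributes $l_al_b\,y$, where $y=R-\frac12$.

The weighted form of Cayley's formula is $\sum_{\mathcal T}\prod l_al_b=n^{k-2}\prod_al_a$. Writing $[x^n]$ for the coefficient of $x^n$, we obtain
$$
\lambda_{SU(n)}=\sum_{k\ge1}\frac{y^{k-1}n^{k-2}}{k!}\,[x^n]\big(-\log(1-x)\big)^k
=\frac{[x^n](1-x)^{-ny}}{n^2y}=\frac1{n^2}\binom{ny+n-1}{n-1}.
$$
This is an identity of polynomials in $y$, and it is the stated formula. ∎

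The first cases are as follows.

| $n$ | $2$ | $3$ | $4$ |
|---|---|---|---|
| $\lambda_{SU(n)}(L(p,q))$ | $R/2$ | $(36R^2-1)/72$ | $R(16R^2-1)/24$ |

**Remark 5.2.** For $n=2$ the value is $\pm p\,s(q,p)$. Up to the orientation convention, this is $|H_1|$ times Walker's invariant [Wal]. We expect the same relation for all rational homology spheres, but have not proved it.

If $m=R+\frac12>1$, Stirling's formula shows that
$$\lambda_{SU(n)}(L(p,q))^{1/n}\longrightarrow \frac{m^m}{(m-1)^{m-1}}$$
as $n\to\infty$ through integers prime to $p$. For integral $m$, the binomial coefficient in Theorem 5.1 is the one that occurs in the Donaldson–Thomas invariants of the $m$-loop quiver [R]. Connected sum and surgery formulae for $N_G$ and $\lambda_G$ in general remain open.
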